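\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\das}{\dashrightarrow}
\newcommand{\hm}[1]{\langle #1\rangle}

\begin{document}
\title{Strong factorization of birational maps in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the strong factorization conjecture holds up to an isomorphism in codimension one, in every dimension. A birational map between nonsingular projective varieties in characteristic zero becomes an isomorphism in codimension one after blowing up smooth centers on each side, away from the locus where it is already an isomorphism. The two resulting varieties can also be made piecewise isomorphic.
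\end{abstract}

\maketitle
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}
The ground field $K$ is algebraically closed and has characteristic zero.

\subsection{Statement of the main result}
The weak factorization theorem \cite[Theorem 0.1.1]{AKMW}, \cite{W2} writes a birational map of complete nonsingular varieties as a chain of smooth blowings up and down, with no control on their order. The strong factorization conjecture \cite[Conjecture 0.2.1]{AKMW}, which goes back to Hironaka \cite{Hir}, asks that the blowings up all come first. We prove this outside subsets of codimension two.

\begin{theorem}\label{main}
Let $\phi:X_1\das X_2$ be a birational map of complete nonsingular varieties which is an isomorphism on a dense quasi-projective open set $U$. There is a commutative diagram
$$\begin{array}{ccc}
Y_1&\stackrel{\psi}{\das}&Y_2\\
\downarrow&&\downarrow\\
X_1&\stackrel{\phi}{\das}&X_2
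\end{array}$$
with $Y_1,Y_2$ nonsingular and projective, such that:
\begin{enumerate}
\item each $Y_i\to X_i$ is a composite of blowings up with smooth irreducible centers disjoint from $U$;
\item $\psi$ is an isomorphism in codimension one, that is, neither $\psi$ nor $\psi^{-1}$ contracts a divisor;
\item $Y_1\setminus U$ and $Y_2\setminus U$ can be cut into finitely many pairwise isomorphic locally closed pieces, so that $Y_1$ and $Y_2$ have the same Hodge numbers;
\item each $Y_i\setminus U$ is a simple normal crossings divisor, and $\psi$ is toroidal.
\end{enumerate}
\end{theorem}

Quasi-projectivity of $U$ is automatic if one of the $X_i$ is projective. Applying toroidal weak factorization \cite[Theorem 2.7.1]{AKMW} to $\psi$ gives back weak factorization for $(\phi,U)$. Strong factorization would be the assertion that $\psi$ can be made an isomorphism. \emph{We do not prove this}; see Section \ref{problems}.

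\subsection{Earlier work}
Weak factorization was first proved for toric maps \cite{W1,Mor}, and it now holds functorially for quasi-excellent schemes of characteristic zero \cite{AT}. Strong factorization is classical for surfaces, and it holds along a valuation by work of Cutkosky \cite{Cut1} and Karu \cite{Karu}. Adiprasito and Pak \cite{AP} proved the toric version with weighted blowings up, which pass through singular varieties. Very recently Tschinkel and Zhang \cite{TZ} proved Oda's toric conjecture in dimension three. With Cutkosky's toroidalization \cite{Cut2}, this settles strong factorization for projective threefolds. Theorem \ref{main} is therefore of interest in dimension four and higher.

Part (3) is related to Gromov's question on cutting and pasting complements, discussed in \cite{LS}. Without blowing up, the complements of $U$ need not be piecewise isomorphic even when they have the same class in the Grothendieck ring \cite{Bor}.

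\subsection{Matching divisors}
Any given divisor of $X_2$ can be extracted from $X_1$ by smooth blowings up. Doing so creates further divisors, which must be extracted from $X_2$, and so on. We need a finite set of divisors which is closed under this process.

For a toroidal map, the primitive lattice points of bounded height form such a set. The computation is the one used to terminalize a normal crossings pair \cite[\S2.3]{KM}. We then correct the numbers of smaller strata by performing the same two blowings up in opposite orders on the two sides.

\subsection{Toroidalization}
Most of the paper is spent making $\phi$ toroidal by smooth blowings up outside $U$. This is a case of \cite[Problem 6.2.1]{AKMW}. The results in the literature treat dimension three \cite{Cut2}, are local \cite{Cut1,BB}, or allow more general modifications \cite{AK,ATW2}, so we include a proof.

Several of its ingredients are borrowed. Logarithmic orders, clean ideals, and the plan of a relative procedure which succeeds after a change of base come from Abramovich, Temkin and W{\l}odarczyk \cite{ATW1,ATW2}. Homogenized ideals and the gluing argument are due to W{\l}odarczyk \cite{W3}; see also \cite{Kol}. The centers of \cite{ATW1,ATW2} involve roots of monomials, which we cannot use. Their role is taken by the \emph{adapted} centers of Section \ref{adapted}.

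\subsection{Outline of the paper}
Section \ref{prelim} sets up the logarithmic language. Section \ref{reduction} gives an order reduction procedure for ideals together with one function. Section \ref{tor} deduces toroidalization by induction on the dimension of the target. Theorem \ref{main} is proved in Section \ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{Log varieties and their models}
A \emph{log variety} $X$ is a toroidal embedding without self-intersection \cite{KKMS}, possibly disconnected, regarded as a logarithmic scheme \cite{Kato}. Its boundary is $\partial X$, and its \emph{interior} is $X\setminus\partial X$. A \emph{monomial} is a local regular function which is invertible on the interior. Morphisms send interior to interior, fiber products are saturated, and $\Omega$ denotes logarithmic differentials. A morphism $f:X\to B$ is log smooth if and only if $f^*\Omega_B\to\Omega_X$ is injective over every residue field. In that case we write $F$ for the dual of $\Omega_{X/B}$.

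The proper toroidal modifications of $X$ are its \emph{models}. They correspond to subdivisions of the cone complex, and they are exactly the proper birational log smooth morphisms to $X$. If $X$ is nonsingular, any finite set of subdivisions of its cones is dominated by a sequence of blowings up of closures of strata \cite{DP,AMR}. Hence models of open subsets, of \'etale covers, and of subvarieties transversal to the strata are dominated by pullbacks of models of $X$.

\emph{Until Section \ref{proof} we do not distinguish between models.} Precisely, points, open sets, ideals and morphisms are those of the inverse limit of the models, which is Kato's valuative space. This space is quasi-compact, and at each of its points one of any two monomials divides the other. We use quasi-compact open sets and finitely generated ideals, so any finite amount of data is defined on a model. We call $X$ projective if it has a projective model.

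An ideal is \emph{monomial} if it is locally generated by one monomial. Sums and factors of monomial ideals are monomial, and monomial ideals are stable under $F$.

\subsection{Centers and towers}
Let $X\to B$ be log smooth. Functions $y_1,\dots,y_r$ vanishing at $p$ are \emph{coordinates} at $p$ if their differentials are independent in $\Omega_{X/B}\otimes k(p)$. Their zero locus, with the induced boundary, is then log smooth over $B$ near $p$.

\begin{definition}
A \emph{center} relative to $B$ is an ideal $\fc$ which at each point of $V(\fc)$ has the form $(y_1,\dots,y_r,q)$, where $r\ge1$, the $y_i$ are coordinates, and $q$ is a monomial or zero. The boundary of its blowing up $X'$ is the preimage of $\partial X\cup V(\fc)$. We write $e$ for a local generator of $\fc\cO_{X'}$, and $F_\fc\subset F$ for the derivations preserving $\fc$.
\end{definition}

\begin{lemma}\label{blowup}
The blowing up $X'$ is a log variety, log smooth over $B$, and $\Omega_{X'}$ is generated by $\Omega_X$ and the forms $dy_i/e$. The sheaf $F'$ of $X'/B$ is generated by $F_\fc$; in particular $eF\subset F'$. A morphism of log varieties $Z\to X$ lifts to $X'$ if and only if $\fc\cO_Z$ is monomial.
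\end{lemma}

{\bf Proof.} Locally $X$ is smooth over $\Spec K[P][y_1,\dots,y_r]$, with $q\in P$ or $q=0$. The $q$-chart of the blowing up has ring $K[P][y_i/q]$. The $y_1$-chart is obtained from the toric ring $K[P][y_1,q/y_1]$ by adjoining the variables $y_i/y_1$, $i>1$. These charts are toroidal and give the formula for $\Omega_{X'}$, hence log smoothness.

Complete the $dy_i$ to a basis of $\Omega_{X/B}$, with dual basis $\partial_i,\theta_k$. Then $F'$ has basis $e\partial_i,\theta_k$, while $F_\fc$ is generated by $\fc F$ and the $\theta_k$. The last assertion is the universal property of blowing up. \qed

\medskip
A \emph{tower} is a finite sequence of blowings up of centers; steps with unit center are ignored. Unless a base is specified we take $B=\Spec K$, and a relative tower is also a tower in this sense. Towers pull back to towers under log smooth morphisms, and relative towers do so under base change.

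Given $X\to Y$, a tower $T$ on $X$ is \emph{natural over $Y$} if $\sigma^*T=T|_{X^\circ}$ for every open $X^\circ\subset X$ and every log smooth $Y$-morphism $\sigma:X^\circ\to X$. Such a $\sigma$ then lifts to the top of the tower, so a succession of natural towers is natural.

\subsection{First integrals}
We use linear nested approximation \cite{CPR}, a special case of a theorem of Popescu, in the following form. Let $A\to R$ be a local homomorphism of henselizations of $K$-varieties at closed points. Suppose that a system of linear equations over $R$ has a solution with some unknowns in $\widehat A$ and the others in $\widehat R$. Then it has arbitrarily close solutions with these unknowns in $A$ and $R$, respectively. (To reduce to rings of algebraic power series, include generators of the maximal ideal of $A$ among those of $R$.)

\begin{lemma}\label{integrals}
Let $X\to B$ be log smooth, $p$ a closed point of a model, $S$ an $F$-stable ideal, and $g$ a function with $F(g)\subset S$. After replacing $X$ by an \'etale neighborhood of $p$, there is a factorization $X\to V\to B$, where $V\to B$ is log \'etale and is \'etale over the interior of $B$, and the following hold.
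\begin{enumerate}
\item[(a)] $S$ is generated by functions $mc/u$, where $m$ is a monomial on $X$, $u$ is a monomial on $V$, and $c\in\cO(V)$.
\item[(b)] $g\equiv g_0\pmod S$ for some $g_0\in\cO(V)$.
\item[(c)] If each of $y,y'$ is a coordinate at $p$, there is a $B$-morphism $\rho:X\to H_0$ such that $(\rho,y)$ and $(\rho,y')$ are strict and \'etale to $H_0\times\bA^1$ near $p$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Let $R$ be the henselian local ring at $p$. Let $P$ and $Q$ be the monoids of monomials modulo units at $p$ and at its image. Fix a chart $Q\to\cO_B$. Write $Q^{gp}=Q_0\oplus Q_1$, with $Q_0$ the kernel of $Q^{gp}\to P^{gp}$, and let $L\subset P^{gp}$ be the saturation of the image. Since $R^\times$ is divisible, we can choose a chart $P\to R$ compatible with the given one on $Q_1$.

Let $b$ be the list consisting of parameters along the stratum of $B$, and of the functions $w-w(p)$ for $w$ in a basis of $Q_0$. By log smoothness, $b$ extends to a system of parameters $b,z$ along the stratum of $p$. Then $\widehat R=K[[P]][[b,z]]$, and $F$ is spanned by the $\partial/\partial z_i$ and the toric derivations given by $L^\perp$. We take for $V$ a small \'etale neighborhood of the origin in $\Spec K[P\cap L][b]$. It maps to $B$ and has the stated properties, because the image of $Q$ spans $L\otimes\mathbb Q$.

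The ideal $S\widehat R$ is homogeneous for the degree in $z$ and for the grading by $P^{gp}/L$. Differentiating, we see that it has homogeneous generators independent of $z$. The intersection of $P$ with a coset of $L$ is finitely generated over $P\cap L$. So each generator is a finite sum $\sum m_ic_i$, with the $m_i$ in one coset and $c_i\in\widehat\cO_V$. By nested approximation we can make the $c_i$ algebraic while keeping the sum in $S$. Close approximations still generate $S$, by the Artin--Rees and Nakayama lemmas. As $m_i/m_1$ is a ratio of monomials on $V$, this proves (a).

All homogeneous components of $g$ of nonzero degree lie in $S\widehat R$, and the remaining one lies in $\widehat\cO_V$. Approximation gives (b).

For (c), both $y$ and $y'$ have a nonzero linear term in $z$. After a general linear change of $z$, both involve $z_1$. Let $\rho$ be the projection which forgets $z_1$. \qed

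\subsection{Orders}
For an ideal $I$ put $DI=I+F(I)$. We say that $I$ is \emph{prepared} if $\mu=\bigcup_jD^jI$ is locally monomial or zero. Then $I=\mu I^{\cl}$, where the \emph{clean part} $I^{\cl}$ is taken to be $\cO$ where $I=0$. The \emph{order} of $I$ at $p$ is the least $j$ such that $D^jI=\mu$ at $p$. Orders of clean ideals add under products, as one sees from Taylor expansion in a commuting basis of $F$.

If $B=\Spec K$, every ideal is prepared, by Lemma \ref{integrals}(a).

For an ideal $M$, the \emph{homogenization}
$$\hm I_M=\sum_{j\ge0}M^jD^jI$$
is the smallest ideal which contains $I$ and is stable under the derivations $MF$.

\begin{lemma}\label{gauss}
If $y\in M$ is a coordinate at $p$, then $\hm{yI}_M=\hm{MI}_M=M\hm I_M$ near $p$.
\end{lemma}

{\bf Proof.} The ideal $M\hm I_M$ is stable under $MF$, so it is enough to show that it lies in $A=\hm{yI}_M$. Work in completions at closed points of $V(y)$ on a model. As $A$ is stable under $y\partial_y$, it is homogeneous in $y$. If $\sum y^kf_k\in I$, then $y^{k+1}f_k\in A$, and applying $M\partial_y$ gives $My^kf_k\subset A$. Thus $I\subset(A:M)$. The latter ideal is stable under $MF$ by the Leibniz rule, so it contains $\hm I_M$. \qed

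\section{Order reduction}\label{reduction}
In this section $X\to B$ is log smooth, and centers on $X$ are relative to $B$.

\subsection{Adapted centers}\label{adapted}
\begin{definition}
A \emph{datum} $(M,\cI,I_0,g)$ consists of ideals $M$ and $I_0$, a family $\cI$ of ideals of which all but finitely many are locally monomial or zero, and locally defined functions $g$. We require the submodule
$$\cO\,dg+I_0\Omega_{X/B}+\cO\,dI_0\subset\Omega_{X/B}$$
to be globally defined, and we identify choices of $g$ giving the same submodule.

Put $J=F(g)+DI_0$. The datum is \emph{prepared} if $J$ and all members of $\cI$ are. Its \emph{order} is then the order of $\Pi=J^{\cl}\prod_{I\in\cI}I^{\cl}$.
\end{definition}

\begin{definition}
Let $\fc$ be a center. An ideal is \emph{standard} if it is a finite sum of ideals $m\fc^j$ with $m$ a monomial; the empty sum is allowed. The center is \emph{adapted} to the datum if $M\subset\fc$ and, at each point of $V(\fc)$:
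\begin{enumerate}
\item $\hm I_\fc$ is standard for all $I\in\cI$;
\item $N=\hm{I_0+\fc F(g)}_\fc$ is standard, and $F_\fc(g)+N=(n)+N$ with $n$ a monomial or zero.
\end{enumerate}
The \emph{transform} of the datum on $X'$ is obtained by replacing $M$ by $e^{-1}M\cO_{X'}$ and pulling back $\cI$, $I_0$ and $g$. A tower is adapted if each center is adapted to the current transform.
\end{definition}

Standard ideals are stable under $F_\fc$, so these conditions do not depend on the choice of $g$. Note that the ideal $J'$ of the transform is computed with $F'$, and is not the pullback of $J$.

\begin{lemma}\label{effect}
Blow up an adapted center for a prepared datum. Then the transform is prepared, and its order at a point $p'$ is at most the order $a$ at the image of $p'$. If equality holds and $a>0$, then at $p'$
$$e^{-1}(D^{a-1}\Pi)\cO_{X'}\subset D'^{\,a-1}\Pi'.$$
\end{lemma}

{\bf Proof.} We may assume that $p'$ lies over $V(\fc)$. We work in its local ring $\cO'$ and discard zero ideals, which remain zero. Since $eF\subset F'$, any ideal $I$ satisfies
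\begin{equation}\label{derive}
e^j(D^jI)\cO'\subset D'^{\,j}(I\cO').
\end{equation}

Let $I\in\cI$ have monomial part $\mu$ and order $b$. The ideal $\hm I_\fc\cO'=\sum_{j\le b}e^j(D^jI)\cO'$ is generated by a monomial $\mu'$, so one of the summands equals $(\mu')$. By \eqref{derive}, $I'=I\cO'$ is prepared, with monomial part $\mu'$ and order at most $b$. If the order is $b$, then $(\mu')=(e^b\mu)$, and so $I^{\cl}\cO'=e^bI'^{\,\cl}$.

Now let $\mu$ and $b$ refer to $J$. By Lemma \ref{gauss}, $N=I_0+\fc\hm J_\fc$. Hence
$$N\cO'=I_0\cO'+\sum_{j\le b}e^{j+1}(D^jJ)\cO'=(\nu)$$
for a monomial $\nu$. As $F_\fc$ generates $F'$, we have $J'+(\nu)=(n,\nu)$. If $n\notin(\nu)$, then $J'=(n)$ by Nakayama's lemma. Otherwise $J'\subset(\nu)$, and one of the displayed summands equals $(\nu)$. Since $J'$ contains $I_0$ and $eJ$, formula \eqref{derive} shows that $J'$ is prepared, with monomial part $\nu$ and order at most $b$. If the order is $b>0$, then $(\nu)=(e^{b+1}\mu)$, and $eJ\subset J'$ gives $J^{\cl}\cO'\subset e^bJ'^{\,\cl}$. This inclusion is trivial for $b=0$.

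Thus no order increases. If the total is unchanged, then $\Pi\cO'\subset e^a\Pi'$, and the last assertion follows from \eqref{derive}. \qed

\subsection{Restriction to a hypersurface}
Consider a prepared datum, and suppose that $y\in M$ is a coordinate at every point of $H=V(y)$. Put
$$I^\sharp=\hm I_M\quad(I\in\cI),\qquad I_0^\sharp=\hm{I_0+MF(g)}_M.$$
The \emph{coefficient datum} on $H$ is $(M|_H,\cI_H,I_0^\sharp|_H,g|_H)$. Here $\cI_H$ consists of $M|_H$ and of the ideals $(D^jI^\sharp)|_H$ and $(D^jI_0^\sharp)|_H$, for $I\in\cI$ and $j\ge0$.

\begin{lemma}\label{extend}
Suppose that an adapted tower for the coefficient datum ends with a prepared datum of order zero along the zero set of the transform of $M|_H$. Then it extends to an adapted tower on $X$, and one further adapted blowing up makes the transform of $M$ the unit ideal.
\end{lemma}

{\bf Proof.} Extend each center $\fc_H$ on $H_i\subset X_i$ by taking its preimage $\fc$ in $\cO_{X_i}$. The assertion is \'etale local along $H$, so by Lemma \ref{integrals}(c) we may assume $X=H\times\bA^1$. Then $X_i$ contains the open set $H_i\times\bA^1$, with last coordinate $y_i=y/\epsilon$, where the monomial $\epsilon$ is the product of the exceptional equations so far. The transform $M_i$ contains $y_i$ and is the unit ideal off this open set. We have $M_i\subset\fc=(y_i)+\fc_H$.

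At the end of the tower, $M_i=(y_i,q)$ with $q$ a monomial or zero, because $M|_H\in\cI_H$. We take this ideal as the last center. It remains to check that all these centers are adapted. We write $\hm{\ }$ for $\hm{\ }_\fc$ and omit pullbacks.

Let $A$ be $I^\sharp$ or $I_0^\sharp$. Being stable under $yF$, it is homogeneous in $y$, and its coefficient ideals satisfy $D_HC_j\subset C_{j+1}$. It follows, on passing to completions, that near $H$
$$A=\sum_jy^jC_j,\qquad C_j=(D^jA)|_H.$$
By Lemma \ref{gauss}, on $X_i$ we have $\hm A=\sum\epsilon^j\fc^j\hm{C_j}$. At the last step $C_j$ is monomial or zero. At an earlier step $\hm{C_j}_{\fc_H}$ is a sum of ideals $m\fc_H^k$, and $\hm{m\fc_H^k}=m\fc^k$ by Lemma \ref{gauss}, since $\fc_H$ contains a coordinate. In both cases $\hm A$ is standard. Moreover $MF=M_i\epsilon F\subset\fc F_i$, so $\hm I=\hm{I^\sharp}$. This proves condition (1).

The same inclusion gives $I_0^\sharp\subset N$. Put $g_H=g|_H$. Since $y\partial_yg\in I_0^\sharp$, homogeneity gives $g-g_H\in I_0^\sharp$. Therefore
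$$N=\hm{I_0^\sharp}+\hm{\fc F_{H_i}(g_H)}.$$
At an earlier step, Lemma \ref{gauss} allows us to replace $\fc$ by $\fc_H$ inside the second bracket. So $N=\hm{I_0^\sharp}+\hm{N_H}$, where $N_H$ is the ideal of condition (2) on $H_i$, and this is standard as before. The module $F_\fc$ is generated by $\fc F_i$ and the derivations on $H_i$ which preserve $\fc_H$. Hence the rest of (2) follows from its counterpart on $H_i$.

At the last step, $C_0=I_0^\sharp|_H$ is monomial or zero, and so is $F_{H_i}(g_H)+C_0=(n)$. Then $N=\hm{I_0^\sharp}+n\fc$ is standard. Here $F_\fc$ is generated by $\fc F_i$ and $F_{H_i}$, so $F_\fc(g)+N=(n)+N$. \qed

\begin{lemma}\label{glue}
Let $y,y'\in M$ be two functions as above. There are strict \'etale $B$-morphisms $\varphi,\varphi':V\to X$, whose images contain $V(M)$, such that:
\begin{enumerate}
\item $\varphi^*y=\varphi'^*y'$, and the two coefficient data have the same pullback to this hypersurface;
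\item every adapted tower has the same pullback by $\varphi$ and by $\varphi'$.
\end{enumerate}
\end{lemma}

{\bf Proof.} It suffices to work near a closed point $p\in V(M)$ of a model, and then take a finite disjoint union. Let $V$ be a small neighborhood of $(p,p)$ in the fiber product of the maps $(\rho,y)$ and $(\rho,y')$ of Lemma \ref{integrals}(c). On completions, its two projections differ by the automorphism
$$f\mapsto\sum_k(y'-y)^k\,\partial_y^kf/k!.$$
This preserves the ideals which are stable under $MF$. By Lemma \ref{gauss} it changes $g$ by an element of $I_0^\sharp$. This proves (1).

The automorphism changes each function by an element of $M$, and each monomial by a factor in $1+M$. So a center containing $M$ has the same pullback by both maps. Functions on a finer model are generated by ratios of monomials, and functions on the blowing up by ratios of elements of the center. Hence the lifts of $\varphi$ and $\varphi'$ agree in the same sense modulo $e^{-1}M$, and (2) follows by induction. \qed

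\subsection{The procedure}
We attach a tower to a datum by recursion on the rank of $F$. If the datum is not prepared, the procedure \emph{fails}. If its order is zero along $V(M)$, it stops; this is always the case in rank zero.

Otherwise let $a$ be the maximal order on $V(M)$, and put
$$M^+=M+D^{a-1}\Pi.$$
Then $V(M^+)$ is the set of points of $V(M)$ of order $a$, and $M^+$ contains a coordinate at each of them. Cover $V(M^+)$ by finitely many open sets carrying such a coordinate, and let $H$ be the disjoint union of the resulting hypersurfaces. Apply the procedure to the coefficient datum of $(M^+,\cI,I_0,g)$ on $H$. Extend by Lemma \ref{extend}, glue to a tower on $X$, and start again with the transform of the original datum.

We say that the procedure \emph{succeeds} if there is no failure for some choice of the covers and coordinates.

\begin{proposition}\label{procedure}
When it succeeds, the procedure gives a finite adapted tower, independent of the choices. The centers lie over the locus of positive order, and the final datum has order zero along its $V(M)$. Success and the resulting tower are compatible with base change and with log smooth pullback.
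\end{proposition}

{\bf Proof.} Assume the statement in lower rank. Given two choices of hypersurface, apply it to the \'etale maps of Lemma \ref{glue}. The two towers $T,T'$ satisfy $\varphi^*T=\varphi'^*T'=\varphi^*T'$. No step is lost in these pullbacks, as the maps cover $V(M^+)$, so $T=T'$. Applied to the fiber product of two covers, this gives both the gluing and the independence of choices.

Suppose that after one pass some point of the new $V(M)$ has order $a$. By Lemma \ref{effect}, all its images have order $a$, and the transform of $M^+$ vanishes at each of them and at the point itself. This contradicts Lemma \ref{extend}. So $a$ drops, and the procedure ends.

Under base change or log smooth pullback, the new $F$ maps onto the pullback of $F$. Hence $D$, orders, homogenizations and coefficient data commute with the pullback. A pass pulls back to the corresponding pass if the image meets $V(M^+)$, and to trivial steps otherwise. \qed

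\medskip
For the datum $(0,\{I\},\cO,0)$, with $I$ nowhere the zero ideal, the procedure makes $I$ monomial. It changes nothing where $I$ is monomial already. We call this \emph{principalization}. Over $\Spec K$ it always succeeds.

Let $X\to Y$ be dominant on each component, and let $Y'\to Y$ be a tower. Principalizing on $X$ the pullbacks of its centers, one after another, gives a tower $X'\to X$ with a morphism $X'\to Y'$. We call this \emph{lifting $X$ to $Y'$}. This tower is natural over $Y$, and it is trivial wherever $X$ already maps to $Y'$.

\subsection{Changing the base}
An ideal on a log variety over $B$ is \emph{vertical} if its zero set lies over $\partial B$. Equivalently, it contains a power of the monomial ideal $\tau$ defining $\partial B$ on a model. A tower is vertical if its centers are.

\begin{lemma}\label{descent}
Let $C\to B$ be log smooth. Let $V\to C$ be log \'etale, and \'etale over the interior of $B$. For each vertical ideal $\fb$ on $V$ there is a vertical ideal $\fa$ on $C$ with the following property: if a tower $C'\to C$ makes $\fa$ monomial, then $\fb$ is monomial on $V'=V\times_CC'$.
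\end{lemma}

{\bf Proof.} Work on models, and let $\Gamma$ be the blowing up of $\fb$. It is \'etale over $C$ away from $\partial B$. By the flattening theorem \cite[5.2.2]{RG}, there is a vertical $\fa$ such that the strict transform of $\Gamma$ is flat, hence quasi-finite, over the blowing up of $\fa$. The graph of $V'\das\Gamma$ is then proper, birational and quasi-finite over the normal variety $V'$, so it is isomorphic to $V'$. Thus $\fb\cO_{V'}$ is invertible and supported in the boundary. \qed

\begin{proposition}\label{success}
If $J$ and the members of $\cI$ are vertical, the procedure succeeds after base change by a vertical tower $B'\to B$.
\end{proposition}

{\bf Proof.} We first show that such a base change makes a given vertical ideal $I$ prepared. The ideal $S=\bigcup D^jI$ commutes with base change and contains some $\tau^l$. On finitely many \'etale charts it has generators $mc/u$ as in Lemma \ref{integrals}(a). By Lemma \ref{descent} with $C=B$, and principalization on $B$, we can make each ideal $(c)+u\tau^l$ monomial. At a given point, either $c$ is then a monomial, and so is $mc/u$, or else $mc/u\in\tau^l$. Hence $S$ is monomial.

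The hypothesis passes to transforms. It also passes to coefficient data, because $M^+\supset\Pi$ and $I_0^\sharp\supset M^+J$. We now use induction on the rank, and then on $a$. Change the base to prepare the datum, change it again so that the procedure succeeds on $H$, and carry out one pass. By Proposition \ref{procedure}, later base changes preserve the work already done. \qed

\section{Toroidalization}\label{tor}

\subsection{Morphisms to a relative curve}
\begin{proposition}\label{curve}
Let $f:X\to C$ be a morphism of log varieties which are log smooth over $B$, with $C$ of relative dimension one. Assume that $f$ is log smooth over the interior of $B$. Then there are vertical towers $X'\to X$ and $C'\to C$ such that $X'\to C'$ is a log smooth morphism. The tower on $X$ is natural over $C$, and where $f$ is log smooth it is the pullback of the tower on $C$.
\end{proposition}

{\bf Proof.} A vertical tower on $B$ pulls back to towers on $X$ and $C$ of the required kind, so we make such base changes freely. Let $J$ be the image of the pairing of $F$ with $f^*\Omega_{C/B}$. It is vertical, and $f$ is log smooth exactly off $V(J)$.

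\smallskip
STEP 1. \emph{Making $J$ monomial.} Let $x\in V(J)$, and choose a monomial $u$ such that $d\log u$ generates $\Omega_{C/B}$ at $f(x)$. Its relative residue at $x$ vanishes. So for some $l>0$ and some ratio $t$ of monomials on $B$, the function $y=u^l/t$ is a unit at $x$. One of $y^{\pm1}$ is regular at $f(x)$, so $y$ is a unit there too, and $dy$ generates $\Omega_{C/B}$.

The functions $g=f^*y$ thus define a datum $(0,\emptyset,0,g)$ near $V(J)$, whose ideal is $J$. By Propositions \ref{procedure} and \ref{success}, after a base change and a natural tower with centers over $V(J)$, we may assume that $J$ is monomial.

\smallskip
STEP 2. \emph{Choosing the tower on $C$.} Fix $l$ with $\tau^l\subset J$. By Lemma \ref{integrals}(b), $V(J)$ is covered by finitely many \'etale charts on which $f^*y\equiv g_0\pmod J$, where $dy$ generates $\Omega_{C/B}$ and $g_0\in\cO(V)$. On the open subset of $C\times_BV$ where $y$ is defined and $dy$ is a generator, put
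$$\fb=(y-g_0)+\tau^l.$$
Its pullback to the chart of $X$ is contained in $J$. By Lemma \ref{descent} and Proposition \ref{success}, after a base change there is a vertical tower $C'\to C$, relative to $B$, which makes all these ideals $\fb$ monomial.

Let $E_i$ be the product of the exceptional ideals on its $i$-th stage $C_i$. By Lemma \ref{blowup}, $dy$ generates $E_i\Omega_{C_i/B}$. On the last stage, $dy=d(y-g_0)$ lies in $\fb\Omega_{C'/B}$, because $\fb$ is monomial. Thus the last ideal $E'$ is contained in $\fb$.

\smallskip
STEP 3. \emph{Following the tower on $X$.} We construct $f_i:X_i\to C_i$, with ideal $J_i$, such that at every point
\begin{equation}\label{alt}
J_i=\cO\qquad\text{or}\qquad E_iJ_i=J\cO_{X_i}.
\end{equation}
In particular $J_i$ is monomial. Let $\fc=(z,q)$ be the next center on $C_i$, so that $J_i=F_i(z)$ over $V(\fc)$. There the ideal $D(f_i^*\fc)=(z,q)+J_i$ is $F_i$-stable. After a base change $f_i^*\fc$ is prepared, so this ideal is generated by a monomial $n$. Let $\fd=(z/n,q/n)$ be the clean part of $f_i^*\fc$.

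At a point of $V(\fd)$ we must have $J_i=(n)$, so $z/n$ is a coordinate. Hence $\fd$ is a center. Its blowing up $X_{i+1}$ maps to $C_{i+1}$, since $\fc$ pulls back to $(ne)$. Over $V(\fd)$ we have
$$neJ_{i+1}=F_{i+1}(z)\supset eJ_i=(ne),$$
so $J_{i+1}=\cO$. Elsewhere $X_i$ is unchanged and $J_i=(f_i^*\fc)J_{i+1}$. This proves \eqref{alt} for $i+1$. The construction is natural, and $\fd=f_i^*\fc$ where $J_i=\cO$.

Suppose that the last ideal $J'$ vanishes at some point. This point lies over $V(J)$, and there
$$J\cO=E'J'\subset\fb J'\subset JJ'.$$
This is impossible, since $J$ is invertible. \qed

\subsection{Truncation}
The induction below uses auxiliary projections, which force us to blow up inside the interior. The next lemma will remove these centers. The \emph{exceptional ideal} $E$ of a tower is the product of the pullbacks of its centers.

\begin{lemma}\label{truncate}
To a tower $X'\to X$ and a monomial ideal $\theta$ on $X$ one can attach a tower $X^\theta\to X$, compatibly with log smooth pullback, such that:
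\begin{enumerate}
\item its centers lie over the intersection of $V(\theta)$ with the image of $V(E)$;
\item the open subset of $X'$ where $\theta\subset E$ is also an open subset of $X^\theta$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Let $X_i,\fc_i,E_i$ be the stages, centers and exceptional ideals of the given tower, and let $O_i\subset X_i$ be the open set where $\theta\subset E_i$. We construct $X_i^\theta$ and a monomial ideal $\theta_i$ on it, so that $O_i$ is an open neighborhood of $V(\theta_i)$ in $X_i^\theta$, and $\theta_i=E_i^{-1}\theta$ on $O_i$. We start with $\theta_0=\theta$.

The ideal $\fc_i+\theta_i$ on $O_i$ is a center, and it extends by the unit ideal to $X_i^\theta$. Blow it up, and divide $\theta_i$ by the exceptional ideal to get $\theta_{i+1}$. The locus where $\fc_i$ generates the exceptional ideal contains $V(\theta_{i+1})$. It is isomorphic to $O_{i+1}$, since both are universal among log varieties over $O_i$ on which $\fc_i$ is monomial and contains $\theta_i$. \qed

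\subsection{Induction on the target}
\begin{theorem}\label{toroidalization}
Let $f:X\to Y$ be a morphism of projective log varieties, with $Y$ connected, which is log smooth over the interior of $Y$. There are towers $X'\to X$ and $Y'\to Y$, with centers over $\partial Y$, such that $X'\to Y'$ is a log smooth morphism. The tower on $X$ can be chosen natural over $Y$.
\end{theorem}

{\bf Proof.} We use induction on $k=\dim Y$. Fix a nonsingular projective model of $Y$, with boundary $\partial$.

First, $f$ is log smooth at any point $x$ over a generic point $\eta$ of $\partial$. Indeed, $\Omega_Y$ has a basis $d\log t,du_2,\dots,du_k$ at $\eta$, where $t$ is a uniformizer and the $u_i$ give a transcendence basis of $k(\eta)$. At $x$ the form $d\log t$ has nonzero residue, while the $du_i$ have zero residue and are independent in $\Omega_{k(x)/K}$. Thus $f$ is log smooth outside a closed set $W_0\subset\partial$ of codimension at least two in $Y$. This settles the case $k\le1$, and we assume $k\ge2$.

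\smallskip
STEP 1. \emph{Choosing projections.} We construct closed sets $Z_j\subset Y$ such that $W_j=Z_j\cap\partial$ contains $W_{j-1}$ and has codimension at least two.

Pick a closed point $y\notin\partial$ lying in all the $Z_i$ with $i<j$. Take general hyperplane sections $s_1,\dots,s_{k-1}$ through $y$, and a general hyperplane section $s_0$. The curve $\Gamma=V(s_1,\dots,s_{k-1})$ is smooth, is transversal to $\partial$, and misses $W_{j-1}$. Blowing up the reduced finite set $P_j=\Gamma\cap V(s_0)$ gives a morphism $\pi_j$ to $\PP^{k-1}$. With the empty boundary on $\PP^{k-1}$, it is log smooth along the fiber $\Gamma$.

Choose a hypersurface $R_j\subset\PP^{k-1}$ which misses the point $\pi_j(\Gamma)$, and which contains the images of $W_{j-1}$ and of the locus where $\pi_j$ is not log smooth. Let $Z_j$ be the image of $\pi_j^{-1}(R_j)$ in $Y$. Then $Z_j\cap\Gamma=P_j$. So $y\notin Z_j$, and $Z_j$ contains no component of $\partial$, as each of them meets $\Gamma$.

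After finitely many steps we have $Z_1\cap\dots\cap Z_s\subset\partial$. Fix $l$ with
\begin{equation}\label{null}
I_\partial^{\,l}\subset I_{Z_1}+\dots+I_{Z_s}.
\end{equation}

We shall construct morphisms $f_j:X_j\to Y_j$, starting from $f_0=f$, by towers with centers over $W_j$, the tower on $X$ being natural. Call a valuation $v$ of the function field of a component of $X$ \emph{bad} for $f_j$ if $f_j$ is not log smooth at its center. We require that
\begin{equation}\label{bad}
v(I_{Z_i})>l\,v(I_\partial)\qquad\text{for all $i\le j$ and all $v$ bad for $f_j$.}
\end{equation}
By \eqref{null}, no valuation is then bad for $f_s$, and the theorem follows.

\smallskip
STEP 2. \emph{Making $f_{j-1}$ log smooth with centers over $Z_j$.} Let $G\subset X_{j-1}$ be the log smooth locus of $f_{j-1}$. Blow up $P_j$ and its preimage, obtaining $\widetilde X\to\widetilde Y\to\PP^{k-1}$. Both maps are log smooth over the complement of $R_j$.

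Let $B\to\PP^{k-1}$ principalize $R_j$. Lift $\widetilde X\sqcup\widetilde Y$ to $B$, and apply the induction hypothesis to the resulting morphism to $B$. After renaming the base, we obtain $X^*$ and $Y^*$, both log smooth over $B$. By naturality on the disjoint union, the tower $X^*\to\widetilde X$ is over $G$ the pullback of the tower $Y^*\to\widetilde Y$.

Next lift $X^*\to\widetilde Y$ to $Y^*$, this time using principalization relative to $B$. The ideals involved are vertical, so Proposition \ref{success} applies; we make the necessary base changes on both $X^*$ and $Y^*$. Apart from these, nothing happens over $G$. Finally apply Proposition \ref{curve}.

Altogether we have towers $T_X$ on $X_{j-1}$ and $T_Y$ on $Y_{j-1}$, with centers over $Z_j$, and a log smooth morphism between their tops. Moreover $T_X$ is natural, and $T_X|_G=f_{j-1}^*T_Y$.

\smallskip
STEP 3. \emph{Truncating.} Choose $c$ such that $I_{Z_j}^c$ pulls back into the exceptional ideals of both towers. Apply Lemma \ref{truncate} to both, with $\theta=I_\partial^{\,cl}$. The new centers lie over $W_j$. Let $Y_j$ be the truncation of $T_Y$, and obtain $X_j$ by lifting the truncation of $T_X$ to $Y_j$. These operations preserve naturality.

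Over $G$ the morphism $f_j$ is a base change of $f_{j-1}$. So a valuation which is bad for $f_j$ is bad for $f_{j-1}$. Suppose now that $v(I_{Z_j})\le l\,v(I_\partial)$. Then both exceptional ideals have value at most $v(\theta)$. By Lemma \ref{truncate}(2), the truncated and untruncated towers agree at the centers of $v$. The lifting therefore changes nothing there, and $v$ is not bad. This proves \eqref{bad}. \qed

\section{A proof of the main theorem}\label{proof}
From now on we again distinguish a variety from its models.

\subsection{Returning to smooth centers}
\begin{lemma}\label{smooth}
Let $X$ be a nonsingular log variety, and let $X'\to X$ be a tower with centers over $\partial X$. Then every model of $X'$ is dominated by a model which is obtained from $X$ by blowing up smooth irreducible centers lying over $\partial X$.
\end{lemma}

{\bf Proof.} Any model of a nonsingular log variety is dominated by blowings up of closures of strata. So it suffices to treat a single center $\fc$, which we may assume is a center on $X$ itself, and to produce one model of its blowing up.

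Locally $\fc=(y_1,\dots,y_r,\prod x_i^{k_i})$, where the $x_i$ define distinct boundary components. An irreducible component of $V(\fc)$ is locally of the form $V(y_1,\dots,y_r,x_i)$, hence smooth. Blow it up and divide $\fc$ by the exceptional ideal. The result is a center of the same form in the $x_i$-chart, and is the unit ideal in the other charts. The sum of the multiplicities $k_i$ of the components has dropped by one.

Repeating this, we reach a nonsingular $X''$ on which $\fc$ is the product of the exceptional ideals. So $X''$ maps to the blowing up $X'$ of $\fc$. By Lemma \ref{blowup}, both have logarithmic Jacobian ideal $\fc^r$ over $X$. Thus $X''\to X'$ is log \'etale, and $X''$ is a model of $X'$. \qed

\begin{proposition}\label{reduce}
In Theorem \ref{main} we may assume that the $X_i$ are projective, that the $X_i\setminus U$ are simple normal crossings divisors, and that $\phi^{-1}$ is a toroidal modification.
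\end{proposition}

{\bf Proof.} By Chow's lemma \cite[5.7.14]{RG}, some blowing up of $X_i$ along an ideal supported outside $U$ is projective. Hironaka's principalization and elimination of indeterminacies (\cite{Hir}, \cite[\S1.2]{AKMW}) now give the first two conditions and make $\phi^{-1}$ a morphism, using smooth centers disjoint from $U$. Apply Theorem \ref{toroidalization} to this morphism. Then apply Lemma \ref{smooth}, first to the target and then to the source. \qed

\medskip
Let $\Delta$ be the cone complex of $X_1$. The two varieties now correspond to nonsingular subdivisions $\Sigma_1,\Sigma_2$ of $\Delta$. A \emph{smooth star subdivision} is the star subdivision at the sum of the primitive generators of a cone. It corresponds to blowing up the closure of a stratum.

\subsection{Matching the divisors}
Let $h$ be the function which is linear on each cone of $\Delta$ and equals $1$ on the primitive generators of its rays. Fix $T$ such that $h\le T$ on the primitive generators of all rays of $\Sigma_1$ and $\Sigma_2$. List the finitely many primitive lattice points of $\Delta$ with $h\le T$ as $v_1,v_2,\dots$, in order of nondecreasing $h$.

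\begin{lemma}\label{rays}
Starting from $\Sigma_i$, perform the star subdivisions at $v_1,v_2,\dots$ in turn, skipping the points which already span a ray. Each step is a smooth star subdivision, and the rays of the final complex are exactly those spanned by the $v_j$.
\end{lemma}

{\bf Proof.} Suppose that the current complex is nonsingular and that $v=v_j$ does not span a ray. Let $a_1,\dots,a_r$ be the primitive generators of the smallest cone containing $v$. Then $r\ge2$ and $v=\sum c_ia_i$ with integers $c_i\ge1$. The point $w=\sum a_i$ is primitive and does not span a ray. If $w\ne v$, then $h(w)<h(v)$, so $w$ would already have been inserted. Hence $v=w$, and the step is smooth. The last assertion follows from the choice of $T$. \qed

\medskip
Note that a cone common to $\Sigma_1$ and $\Sigma_2$ is subdivided in the same way on both sides.

\subsection{Matching the strata}
Say that a cone is \emph{interior} to $\kappa\in\Delta$ if its relative interior lies in that of $\kappa$.

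\begin{proposition}\label{count}
After smooth star subdivisions, $\Sigma_1$ and $\Sigma_2$ have the same rays, and for each $\kappa\in\Delta$ and each $d$ they have the same number of $d$-dimensional cones interior to $\kappa$.
\end{proposition}

{\bf Proof.} Call a cone $\sigma\subset\kappa$ \emph{deep} in $\kappa$ if $\dim\sigma=\dim\kappa$ and all its rays are interior to $\kappa$. Any nonsingular cone acquires a deep cone after repeated smooth star subdivisions of cones of its own dimension. A deep cone of $\kappa$ is affected only by subdivisions at cones interior to $\kappa$.

We first arrange that $\Sigma_1$ and $\Sigma_2$ share a deep cone in every $\kappa$. Karu's theorem \cite{Karu} states the following: if two nonsingular cones of full dimension contain a vector with rationally independent coordinates, then some cone containing that vector can be reached from both by smooth star subdivisions. This gives a common cone of full dimension in $\kappa$, and then a common deep cone. We treat the cones $\kappa$ in order of decreasing dimension, so that the deep cones already found are not disturbed.

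Next we apply Lemma \ref{rays}. The rays now agree, and each $\kappa$ still has a common deep cone.

For $\kappa$ of dimension $k$ and a subdivision $\Sigma$, put
$$H_\kappa(x)=\sum_{\sigma\subset\kappa}(x-1)^{k-\dim\sigma},\qquad
p_\kappa(x)=\sum_{\sigma\text{ interior to }\kappa}(x-1)^{k-\dim\sigma},$$
where $\sigma$ runs over $\Sigma$. Thus $H_\kappa$ is the class of the toric variety of $\Sigma|_\kappa$, as a polynomial in $x=[\bA^1]$. The Dehn--Sommerville relations for a triangulated ball read $p_\kappa(x)=x^kH_\kappa(1/x)$; see \cite{St}.

We make the polynomials $p_\kappa$ agree in order of increasing dimension. Suppose that they agree for the proper faces of $\kappa\ne0$. Then the difference $\delta$ of the two polynomials $p_\kappa$ is also the difference of the two $H_\kappa$. Hence $\delta(x)=x^k\delta(1/x)$. Also $\deg\delta\le k-2$, since the rays agree. So $\delta$ is an integral combination of the polynomials
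$$x^a+x^{a+1}+\dots+x^{k-a},\qquad 2\le a\le k/2.$$

Let $\sigma_0$ be a common deep cone. Subdivide it in the same way on both sides, so as to obtain a cone $\sigma$ deep in $\sigma_0$. Put $b=k+1-a$. Choose faces $\alpha,\beta$ of $\sigma$, of dimensions $a,b$, which share exactly one ray. Their stars in $\kappa$ are the same on both sides. Their orbit closures $V_\alpha$ and $V_\beta$ have dimensions $b-1$ and $a-1$, and meet in one reduced point.

Subdivide at $\alpha$ and then at $\beta$ on one side, and at $\beta$ and then at $\alpha$ on the other. The same two rays are added on both sides. Write $\ell_c=x+\dots+x^{c-1}$. Blowing up a smooth center $V$ of codimension $c$ adds $[V]\ell_c$ to the class of a variety. The two orders therefore add
$$[V_\alpha]\ell_a+([V_\beta]+\ell_{a-1})\ell_b
\qquad\text{and}\qquad
[V_\beta]\ell_b+([V_\alpha]+\ell_{b-1})\ell_a$$
to $H_\kappa$. The difference is
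$$\ell_{b-1}\ell_a-\ell_{a-1}\ell_b=x^a+\dots+x^{k-a}.$$
So we can change $\delta$ by this polynomial, with either sign.

By first cutting $\sigma_0$ into many common cones, we can perform as many independent operations of this kind as we need, and reach $\delta=0$. All the subdivisions used are at cones interior to $\kappa$. They leave unchanged the other cones of $\Delta$ of dimension at most $k$, and the deep cones in larger cones of $\Delta$. The induction therefore continues. \qed

\subsection{Conclusion of the proof}
Let $Y_1,Y_2$ correspond to the subdivisions given by Proposition \ref{count}. They are nonsingular and projective, and (1) and (4) of Theorem \ref{main} hold by construction.

The union of $U$ and the strata of codimension one is the toroidal embedding over $X_1$ defined by the subcomplex of rays. It is the same for $Y_1$ and $Y_2$, which gives (2).

The stratum of $Y_i$ attached to a cone $\sigma$ interior to $\kappa$ is a torsor over the stratum of $\kappa$ in $X_1$, under a split torus of dimension $\dim\kappa-\dim\sigma$. Such a torsor is locally trivial in the Zariski topology. Hence Proposition \ref{count} gives (3). \qed

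\section{Problems related to strong factorization}\label{problems}

\subsection{What remains}
By Proposition \ref{reduce}, strong factorization with quasi-projective $U$ would follow if any two nonsingular subdivisions of a cone complex had a common refinement by smooth star subdivisions. We have not been able to prove or disprove this in dimension four or more. Lemma \ref{rays} works because inserting a ray requires only rays of smaller height. We know no comparable bound for the cones created in inserting a given two-dimensional cone.

\subsection{Intermediate questions}
Two statements lie between Theorem \ref{main} and the conjecture. Can $\psi$ be made a composite of standard flips, flops and their inverses between nonsingular varieties? Can it be made a $K$-equivalence, meaning that the canonical divisors of $Y_1$ and $Y_2$ have the same pullback to a common resolution? Our construction gives neither.

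\end{document}
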